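\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathsf{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}

\title[Geodesic gradients and double projective bundles]{Killing Potentials with Geodesic Gradients and Manifolds with Two Projective Bundle Structures}
\author{Claude}
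\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complex projective manifold of Picard number two with two projective bundle structures is rational homogeneous, with a single exception in dimension seven. This classifies, in all dimensions, the compact complex manifolds carrying a K\"ahler metric and a nonconstant Killing potential with a geodesic gradient. It also shows that Kanemitsu's list of simple $K$-equivalences is complete.
\end{abstract}

\maketitle

\section{Introduction}\label{in}
A \emph{Killing potential} on a K\"ahler manifold $(M,g)$ is a real function $\tau$ whose gradient is real-holomorphic. The gradient is called \emph{geodesic} when its nonconstant integral curves are geodesics up to parametrization. In terms of $Q=g(\nabla\tau,\nabla\tau)$, this reads $dQ\wedge d\tau=0$.

The compact K\"ahler surfaces with such nonconstant potentials were classified by Derdzinski \cite{D}, building on \cite{DM}. Derdzinski and Piccione \cite{DP} treated all dimensions under an additional integrability condition, which forces $M$ to be a bundle of projective spaces. Grassmannians show that the condition is not automatic.

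Without it, one meets an open problem of algebraic geometry. The space $Z$ of nontrivial orbits of the complexified gradient flow is a bundle of projective spaces in two ways, over the minimum and the maximum levels of $\tau$. Manifolds with two projective bundle structures also arise as exceptional divisors of simple $K$-equivalences, such as standard and Mukai flops \cite{K2}, and in the theory of $\C^*$-actions of bandwidth one \cite{ORSW}. The basic case is that of Picard number two. It has been settled when both bases are projective spaces \cite{S}, when both fibres are lines \cite{MOS,W,OSWW}, and when each bundle is uniform along the lines in the fibres of the other \cite{ORS}. In all these cases $Z$ is homogeneous. Kanemitsu \cite{K1} found that a sevenfold constructed by Ottaviani is a nonhomogeneous example. It has remained the only known one.

We show here that there are no others (Theorem~\ref{dbl}). It follows that a compact complex manifold admits a K\"ahler metric with a nonconstant Killing potential having a geodesic gradient precisely when it is a $\C^*$-equivariant bundle, over a compact K\"ahler base, with a fibre from an explicit list (Theorem~\ref{kil}). The list consists of projective spaces, even-dimensional quadrics, Grassmannians, spinor varieties, Pasquier's five types of nonhomogeneous horospherical varieties \cite{P}, and one eightfold. The theorem determines the complex manifold together with the vector field $\nabla\tau$. We do not parametrize the metrics.

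For two $\PP^1$-bundles, the proof in \cite{OSWW} rests on finiteness of a reflection group acting on cohomology. Fibres of higher dimension provide no reflections. Our substitute is an inequality (Theorem~\ref{grw}), obtained by iterating two multivalued transformations of truncated characters of the cohomology ring. We combine it with the relations imposed by products of projective spaces in $Z$. This reduces the problem, apart from two manifolds, to the uniform case solved by Occhetta, Romano and Sol\'a Conde \cite{ORS}.

\section{Preliminaries}\label{pr}
Manifolds are connected. Bundles and mappings between complex manifolds are holomorphic. We write $\PP(E)$ for the space of lines in $E$, and $\QQ^n$ for the smooth quadric of dimension $n$. Cohomology has complex coefficients, classes in $H^{2j}$ are said to have \emph{degree} $j$, and pullback symbols are usually omitted. The complete symmetric polynomial of degree $j$ is denoted by $h_j$.

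A \emph{double bundle} is a compact K\"ahler manifold $Z$ with two bundle projections
\[
\pi:Z\to X,\qquad \pi':Z\to Y,
\]
whose fibres are $\PP^p$ and $\PP^q$, respectively, with $p,q\ge1$, and which do not have the same fibres. They need not be projectivizations of vector bundles. Fibre integration of a power of a K\"ahler form shows that $X$ and $Y$ are K\"ahler, and projective if $Z$ is. We call $Z$ \emph{primitive} if any two of its points can be joined by a chain of fibres of $\pi$ and $\pi'$.

Let $V=\operatorname{Ker}d\pi$ and $W=\operatorname{Ker}d\pi'$. A \emph{$V$-line} is a line in a fibre of $\pi$, and a \emph{$W$-line} is a line in a fibre of $\pi'$. We define integers $a,b$ by
\[
\deg V=-a\ \text{ on $W$-lines},\qquad \deg W=-b\ \text{ on $V$-lines}.
\]
All statements about double bundles will also be used with $\pi$ and $\pi'$ interchanged.

\begin{remark}\label{fin}
The mapping $(\pi,\pi'):Z\to X\times Y$ is finite. Indeed, if it contracted a curve, $V$-lines and $W$-lines would have proportional homology classes. Each projection would then contract all fibres of the other.
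\end{remark}

\begin{theorem}[{\cite[Main Theorem]{ORS}}]\label{ors}
Let $Z$ be a projective double bundle of Picard number two. Suppose that the isomorphism type of the bundle $\ell\times_XZ\to\ell$ is the same for all $W$-lines $\ell$, and that of $\ell\times_YZ\to\ell$ is the same for all $V$-lines $\ell$. Then $Z$ is rational homogeneous.
\end{theorem}

\begin{remark}\label{std}
We need the following standard facts.
\begin{enumerate}
\item[(a)] A surjective mapping between compact K\"ahler manifolds induces an injection in cohomology.
\item[(b)] For nef classes $x,y$ on a projective $n$-fold, the sequence $x^{n-j}y^j$ is nonnegative and log-concave, and has no zero between two positive terms (Khovanskii--Teissier; see \cite[\S1.6]{L}).
\item[(c)] Let a vector bundle of rank $t$ on a projective manifold be slope-semistable for some ample class and satisfy $2t\ch_2=c_1^2$. Then its normalized tautological class is nef \cite[Theorem IV.4.1]{N}. In particular, on any smooth rational curve it is a sum of line bundles of equal degrees.
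\item[(d)] If the anticanonical bundle of a projective $n$-fold is the $n$th power of an ample line bundle, then the manifold is $\QQ^n$ and the line bundle is $\cO(1)$ \cite{KO}.
\item[(e)] Let a smooth divisor in a complex manifold be a bundle of projective spaces, with normal bundle of degree $-1$ on the fibres. Then it can be blown down along these fibres, and the result is a complex manifold \cite{FN}.
\item[(f)] A proper submersion with mutually biholomorphic fibres is locally trivial \cite{FG}.
\item[(g)] A vector bundle on $\PP^n$ which is trivial on every line is trivial \cite[\S I.3.2]{OSS}.
\end{enumerate}
\end{remark}

\section{Examples and Two Classification Theorems}\label{ex}
For a simple group $G$, let $G(i,j)$ be the flag manifold $G/(P_i\cap P_j)$, with its projections onto $X=G/P_i$ and $Y=G/P_j$. The maximal parabolic subgroups $P_i$ are numbered as in Bourbaki.

\begin{example}\label{ott}
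The planes in $\QQ^5$ are parametrized by $\QQ^6$, and $B_3(1,3)$ consists of the pairs formed by such a plane and one of its points. Let $Z^\dagger\subset B_3(1,3)$ be the preimage of a smooth hyperplane section of $\QQ^6$. The group $\mathrm{Spin}_7$ is transitive on these sections, so the choice is immaterial. By \cite[Theorem 2.2]{K1}, $Z^\dagger$ is the projectivized Ottaviani bundle. It is a $\PP^2$-bundle over $\QQ^5$ in two ways, and it is not homogeneous.
\end{example}

By a \emph{model} we mean a double bundle from the first column of the following table, with its projections taken in either order. The first nine rows list the rational homogeneous double bundles of Picard number two, as one reads off from the Dynkin diagrams; cf.\ \cite{P,ORS}.
\[
\begin{array}{l|l|l}
Z&(p,q,a,b)&D(Z)\\ \hline
\PP^p\times\PP^q&(p,q,0,0)&\PP^{p+q+1}\\
A_n(1,n),\ n\ge3&(n-1,n-1,1,1)&\QQ^{2n}\\
A_n(k,k+1),\ 1\le k<n&(n-k,k,n-k,k)&\mathrm{Gr}(k+1,n+2)\\
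D_n(n-1,n),\ n\ge4&(n-1,n-1,n-2,n-2)&\mathrm{OG}(n,2n+1)\\
B_n(n-1,n),\ n\ge3&(1,n-1,1,2n-2)&\text{horospherical}\\
B_3(1,3)&(3,2,2,2)&\text{horospherical}\\
C_n(k,k+1),\ 1\le k<n&(2n-2k-1,k,2n-2k,k)&\text{horospherical}\\
F_4(2,3)&(2,2,2,4)&\text{horospherical}\\
G_2(1,2)&(1,1,3,1)&\text{horospherical}\\
Z^\dagger&(2,2,2,2)&\text{an eightfold}
\end{array}
\]
The last column refers to the next construction, called a \emph{drum} in \cite{ORSW}.

\begin{example}\label{drm}
For a model $Z$, the ample generators of the Picard groups give embeddings $X\subset\PP(E)$ and $Y\subset\PP(E')$. The mapping $(\pi,\pi')$ is an embedding, and each projection maps the fibres of the other isomorphically onto linear subspaces. Let
\[
D(Z)\subset\PP(E\oplus E')
\]
be the union of the lines joining $\pi(z)$ to $\pi'(z)$, for $z\in Z$. Then $D(Z)\smallsetminus Y$ is a vector bundle over $X$, and $D(Z)\smallsetminus X$ is one over $Y$. Thus $D(Z)$ is smooth, with Picard group $\mathbb Z$. It is invariant under the $\C^*$-action $t\cdot[e+e']=[e+te']$.

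The identifications in the table are in \cite[\S1]{P}. The five entries marked horospherical are the nonhomogeneous varieties of \cite[Theorem 0.1]{P}.
\end{example}

A \emph{standard drum} is one of these manifolds $D(Z)$, or any $\PP(E\oplus E')$ with $E,E'\ne0$, endowed with the above action.

\begin{theorem}\label{dbl}
Every primitive double bundle is a model. In particular, a projective manifold of Picard number two with two projective bundle structures is either rational homogeneous or isomorphic to $Z^\dagger$.

An arbitrary double bundle is a locally trivial bundle of models over a compact K\"ahler manifold, its projections being the fibrewise ones.
\end{theorem}

\begin{theorem}\label{kil}
For a real vector field $v$ on a compact complex manifold $M$, the following conditions are equivalent.
\begin{enumerate}
\item[(i)] For some K\"ahler metric, $v=\nabla\tau$, where $\tau$ is a nonconstant Killing potential with a geodesic gradient.
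\item[(ii)] $M$ admits a K\"ahler metric, and $v$ is a nonzero multiple of the generator of $(0,\infty)\subset\C^*$ for a holomorphic $\C^*$-action with exactly two fixed components, all normal weights being $1$ at one of them and $-1$ at the other.
\item[(iii)] $M$ is a locally trivial bundle over a compact K\"ahler manifold, possibly a point, whose fibre is a standard drum and whose transition functions commute with $\C^*$. The field $v$ is a nonzero multiple of the generator of the fibrewise action of $(0,\infty)$.
\end{enumerate}
If these conditions hold and $b_2(M)=1$, then $M$ is a standard drum.
\end{theorem}

A \emph{simple $K$-equivalence} is a birational map of projective manifolds, not an isomorphism, which is resolved by one smooth blow-up on each side, the two canonical bundles having the same pullback. By \cite[Theorem 0.2]{K2}, its exceptional divisor is a smooth family of \emph{roofs}. These are Fano double bundles of Picard number two and index $p+1$, with $p=q$. Kanemitsu constructed eight types of roofs, and they are exactly the models with $p=q$. Hence Theorem~\ref{dbl} removes the restrictions on dimension and codimension in \cite[Theorem 0.3]{K2}.

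\begin{corollary}
Every roof, and every simple $K$-equivalence, is of one of the eight types $A_{r-1}\times A_{r-1}$, $A^M_r$, $A^G_{2r-2}$, $C_{3r/2-1}$, $D_r$, $F_4$, $G_2$, $G_2^\dagger$ of \cite{K2}.
\end{corollary}

Theorem~\ref{dbl} is proved in Sections~\ref{p1}--\ref{p3}, and Theorem~\ref{kil} in Section~\ref{p4}.

\section{Chains of Fibres}\label{cf}
Call two points of a double bundle \emph{equivalent} if a chain of fibres joins them. For projective $Z$, the next lemma is due to Kanemitsu \cite[\S2]{K2}.

\begin{lemma}\label{cls}
The equivalence classes are the fibres of a submersion $Z\to B$ onto a compact K\"ahler manifold. Each class is a projective primitive double bundle. A projective double bundle of Picard number two is primitive.
\end{lemma}

\begin{proof}
Let $S_k(z)$ consist of the sequences $(z_0,\dots,z_k)$ with $z_0=z$ such that $z_{i-1},z_i$ lie in one fibre of $\pi$ for odd $i$, and of $\pi'$ for even $i$. It is a tower of projective bundles with sections, and hence a rational projective manifold. Let $\varepsilon_k:S_k(z)\to Z$ send a sequence to $z_k$. The images of the $\varepsilon_k$ form an increasing sequence of irreducible analytic sets. For large $k$ they therefore equal the class $F$ of $z$.

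If $\omega$ is a K\"ahler class on $Z$, the dimension of the image of $\varepsilon_k$ is the largest $j$ with $\varepsilon_k^*\omega^j\ne0$. The manifolds $S_k(z)$ form a smooth family, so this number does not depend on $z$. All classes thus have the same dimension.

Compose local flows of holomorphic sections of $V$ and $W$. This relates any two points of $F$ by a local biholomorphism of $Z$ which sends every point to an equivalent one. Hence $F$ is smooth. For the same reason, the local holomorphic vector fields tangent to all classes span a distribution of constant rank along $F$. It is involutive and contains $V$ and $W$, so one of its leaves is all of $F$, and it equals $TF$. The tangent spaces of the classes consequently form a holomorphic foliation of $Z$.

Each leaf is K\"ahler and dominated by a rational manifold. It is therefore projective and simply connected. Reeb stability now gives the submersion $Z\to B$, and fibre integration gives a K\"ahler class on $B$. If $Z$ is projective, this class may be chosen rational. If also $\dim B>0$, it is linearly independent of ample classes of $X$ and $Y$, as it vanishes on both kinds of lines. The Picard number is then at least three.
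\end{proof}

\emph{From now until the end of Section~\ref{p2}, $Z$ is primitive.} Let $A=\bigoplus_jA_j$ be its even cohomology ring, and $A^X,A^Y\subset A$ those of $X$ and $Y$.

\begin{lemma}\label{cap}
$A^X\cap A^Y=\C$.
\end{lemma}

\begin{proof}
If $\gamma\in A^X\cap A^Y$, then $\varepsilon_k^*\gamma$ is the pullback of $\varepsilon_{k-1}^*\gamma$. For $\gamma$ of positive degree, all $\varepsilon_k^*\gamma$ thus vanish. Some $\varepsilon_k$ is surjective, and Remark~\ref{std}(a) applies.
\end{proof}

\section{Chern Roots}\label{cr}
The nonzero hyperplanes $A^X_1,A^Y_1$ of $A_1$ intersect trivially, so both have dimension one. Let $x\in A_1^X$ and $y\in A^Y_1$ be the rational classes having degree $1$ on $W$-lines and on $V$-lines, respectively. They are ample on $X$ and $Y$. By Remark~\ref{fin}, their positive combinations are ample on $Z$. Evaluation on lines gives
\begin{equation}\label{c1}
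\begin{aligned}
c_1(V)&=(p+1)y-ax,&\qquad c_1(X)&=(q+1+a)x,\\
c_1(W)&=(q+1)x-by,&c_1(Y)&=(p+1+b)y.
\end{aligned}
\end{equation}

Consider the relative Euler sequences
\[
0\to\cO\to\cE\to V\to0,\qquad 0\to\cO\to\cE'\to W\to0.
\]
If $Z=\PP(U)$ over an open subset of $X$, then $\cE=U\otimes\cO(1)$ there. This does not depend on the choice of $U$, so $\cE$ is globally defined. We have $\PP(\cE)=Z\times_XZ$, and $\cO\subset\cE$ corresponds to the diagonal.

The class $e^{-c_1(\cE)/(p+1)}\ch\cE$ is a characteristic class of the projective bundle $\pi$, and so lies in $A^X$. By (\ref{c1}), the same is true of $e^{-y}\ch\cE$. We may thus write, with formal roots,
\[
\ch\cE=\sum_{i=0}^pe^{y-y_i},\qquad \ch\cE'=\sum_{i=0}^qe^{x-x_i},
\]
where symmetric functions of the $y_i$ lie in $A^X$, and those of the $x_i$ lie in $A^Y$. In particular, $\sum y_i=ax$ and $\sum x_i=by$. Put $f_X(T)=\prod(T-y_i)$ and $f_Y(T)=\prod(T-x_i)$. The top Chern classes of $\cE,\cE'$ vanish, that is, $f_X(y)=f_Y(x)=0$. The Leray--Hirsch theorem gives
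\begin{equation}\label{lh}
A=A^X[T]/(f_X)\ \text{ with }T\mapsto y,\qquad A=A^Y[T]/(f_Y)\ \text{ with }T\mapsto x.
\end{equation}
Since $\ch V+\ch TX=\ch W+\ch TY$, we also have
\begin{equation}\label{tan}
\sum_{i=0}^pe^{y-y_i}-\sum_{i=0}^qe^{x-x_i}\ \in\ A^X+A^Y.
\end{equation}

Let $d=\dim Z-p-q$, so that $\dim X=q+d$ and $\dim Y=p+d$. Set $\delta_j=x^{q+d-j}y^{p+j}$. The numbers $\delta_0,\delta_d$ are positive, and hence so are $\delta_0,\dots,\delta_d$, by Remark~\ref{std}(b). As $\pi_*y^{p+j}=h_j(y_0,\dots,y_p)$ and $y^{p+d+1}=0$,
\begin{equation}\label{seg}
h_j(y_0,\dots,y_p)\ne0\ \text{ if and only if }\ 0\le j\le d,
\end{equation}
and likewise for the $x_i$.

The two nonuniform models will be recognized as follows.

\begin{lemma}\label{rec}
Suppose that $q=b=2$, $p\in\{2,3\}$, the class $x$ is the first Chern class of a line bundle on $Z$, and $\prod(1+y_i)=1+2x+2x^2+x^3$. Then $Z$ is $Z^\dagger$ or $B_3(1,3)$.
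\end{lemma}

\begin{proof}
We have $a=2$ and
\[
\sum_jh_j(y_0,\dots,y_p)=\frac1{1-2x+2x^2-x^3}=\frac{1+2x+2x^2+x^3}{1-x^6}.
\]
By (\ref{seg}), $d\le3$. If $d\le2$, then (\ref{seg}) gives $x^{d+1}=0$, although $\dim X=d+2$. So $d=3$. The line bundle with class $x$ descends to $X$, and $c_1(X)=5x$. By Remark~\ref{std}(d), $X=\QQ^5$, with hyperplane class $x$.

Each fibre of $\pi'$ is now mapped by $\pi$ isomorphically onto a plane. Hence $Z$ is the pullback of $B_3(1,3)\to\QQ^6$ under a mapping $\varphi:Y\to\QQ^6$. As $c_1(W)=3x-2y$ in both double bundles, $\varphi$ pulls the hyperplane class back to $y$. Since $c_1(Y)=(p+3)y$ and $\dim Y=p+3$, we get $Y=\QQ^{p+3}$, and $\varphi$ is induced by a linear map. The projectivized kernel of that map misses $Y$, so it is empty or a point. In the latter case $\varphi(Y)$ would be a linear space of dimension $p+3$ in $\QQ^6$, which is impossible. Thus $\varphi$ is an isomorphism onto $\QQ^6$ or onto a smooth hyperplane section.
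\end{proof}

\section{A Growth Inequality}\label{gi}
For $1\le k\le\min(p,q)$, consider the condition
\begin{equation}\tag{$\mathrm M_k$}
A^X_j=\C x^j\ \text{ and }\ A^Y_j=\C y^j\quad\text{for all }j\le k.
\end{equation}
When it holds, we define rational numbers $\lambda_j,\mu_j$, for $1\le j\le k$, by
\[
\textstyle\sum_iy_i^j=\lambda_jx^j,\qquad\sum_ix_i^j=\mu_jy^j.
\]
Condition $(\mathrm M_1)$ is always satisfied, with $\lambda_1=a$ and $\mu_1=b$.

\begin{theorem}\label{grw}
Assume $(\mathrm M_k)$. Let $r\ge0$ be such that any $p+1$ complex numbers whose first $k$ power sums are $\lambda_1,\dots,\lambda_k$ include one of modulus at least $r$. Let $s\ge0$ have the same property for $q+1$ numbers and $\mu_1,\dots,\mu_k$. Then $rs\le1$.
\end{theorem}

\begin{proof}
A \emph{character of level} $m$ is a linear functional $\phi$ on $A_0\oplus\dots\oplus A_m$ such that $\phi(1)=1$, and $\phi(\alpha\beta)=\phi(\alpha)\phi(\beta)$ whenever $\deg\alpha+\deg\beta\le m$. By $(\mathrm M_k)$ and (\ref{lh}), the monomials in $x,y$ of degree at most $k$ form a basis of $A_0\oplus\dots\oplus A_k$. So there is a character of level $k$ with $\phi(x)\ne0$.

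Suppose that $rs>1$. We show that if a character with $\phi(x)\ne0$ exists at a level $m\ge k$, then one exists at level $m+1$. This contradicts nilpotency of $x$.

By a \emph{relation} $R$ we mean an equality $\sum\alpha_i\beta_i=0$ in $A_{m+1}$, where $\alpha_i,\beta_i$ are homogeneous of positive degrees with sum $m+1$. Put $R(\phi)=\sum\phi(\alpha_i)\phi(\beta_i)$. A character $\phi$ of level $m$ extends to level $m+1$ if and only if $R(\phi)=0$ for every relation $R$.

\smallskip
\emph{Step 1: two moves.} Let $\phi$ have level $m$. For a homogeneous $\alpha(T)\in A^X[T]$ of total degree at most $m$, let $\alpha^\phi\in\C[T]$ arise by applying $\phi$ to the coefficients. If $m>p$, this defines $f_X^\phi$, and $\phi(y)$ is a root of it. If $m\le p$, we define $f^\phi_X$ differently: apply $\phi$ to the coefficients of $f_X$ of degrees at most $m$, replace those of degrees $m+1,\dots,p$ by zero, and choose the constant term so that $\phi(y)$ is a root.

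Choose a root $\zeta$ of $f_X^\phi$ of largest modulus, and set $\phi'(\alpha(y))=\alpha^\phi(\zeta)$. By (\ref{lh}), $\phi'$ is a well-defined character of level $m$, equal to $\phi$ on $A^X$. Since $k\le\min(m,p)$, the first $k$ power sums of the roots of $f_X^\phi$ are $\lambda_j\phi(x)^j$. Hence
\begin{equation}\label{mov}
|\phi'(y)|\ge r|\phi(x)|,\qquad|\phi'(y)|\ge|\phi(y)|.
\end{equation}
We call the passage from $\phi$ to $\phi'$ an \emph{$X$-move}, and define \emph{$Y$-moves} symmetrically.

\smallskip
\emph{Step 2: moves preserve every $R(\phi)$.} Lift $\alpha_i,\beta_i$ to homogeneous elements of $A^X[T]$. Then $\sum\alpha_i(T)\beta_i(T)=f_X(T)\gamma(T)$, where $\gamma$ is homogeneous of degree $m-p$, and $\gamma=0$ if $m<p$. For $j\ge1$, comparing the coefficients of $T^j$ gives an identity in $A^X$ of degree $m+1-j\le m$, which $\phi$ respects. Therefore
\[
\textstyle\sum\alpha_i^\phi\beta_i^\phi-f_X^\phi\gamma^\phi
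\]
is a constant polynomial. Its values at the roots $\phi(y)$ and $\zeta$ of $f_X^\phi$ are $R(\phi)$ and $R(\phi')$.

\smallskip
\emph{Step 3: iteration.} Start from $\phi_0$ with $\phi_0(x)\ne0$. Apply $X$-moves and $Y$-moves alternately, beginning with an $X$-move, to obtain $\phi_1,\phi_2,\dots$. Put $t_n=|\phi_{2n}(x)|$. By (\ref{mov}) and its counterpart for $Y$-moves, the sequences $|\phi_i(x)|$ and $|\phi_i(y)|$ are nondecreasing, and
\[
t_{n+1}\ge s\,|\phi_{2n+2}(y)|\ge rs\,t_n.
\]
Thus $t_n$ grows at least geometrically, and $|\phi_i(x)|,|\phi_i(y)|$ are $O(t_n)$ for $i\le2n$. We claim that
\begin{equation}\label{bnd}
\max_{i\le2n}|\phi_i(\alpha)|=O(t_n^j)\quad\text{for every }\alpha\in A_j,\ j\le m.
\end{equation}
This is clear for $j=0$. For $j>0$, write $\alpha=\alpha^X+y\beta=\alpha^Y+x\beta'$, with $\alpha^X\in A^X_j$, $\alpha^Y\in A^Y_j$ and $\beta,\beta'\in A_{j-1}$. An $X$-move does not change the value of $\alpha^X$, nor does a $Y$-move change that of $\alpha^Y$. By induction on $j$, each of the two moves leading from $\phi_{2n-2}$ to $\phi_{2n}$ changes the value of $\alpha$ by $O(t_n^j)$. Summing a geometric series, we get (\ref{bnd}).

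Define characters $\psi_n$ by $\psi_n=t_n^{-j}\phi_{2n}$ on $A_j$. By (\ref{bnd}), a subsequence converges to a character $\psi$ of level $m$, with $|\psi(x)|=1$. Step 2 gives $R(\psi_n)=t_n^{-m-1}R(\phi_0)\to0$ for every relation $R$. So $\psi$ extends to level $m+1$.
\end{proof}

\begin{corollary}\label{ineq}
The following statements hold.
\begin{enumerate}
\item[(a)] $ab\le(p+1)(q+1)$.
\item[(b)] Under $(\mathrm M_2)$, we have $NN'\le(p+1)(q+1)$, where
\[
N=\max\Big\{\lambda_2,\ \frac{2a^2}{p+1}-\lambda_2\Big\},\qquad N'=\max\Big\{\mu_2,\ \frac{2b^2}{q+1}-\mu_2\Big\}.
\]
\item[(c)] Let $q\le p$ and $a>0$. If $(\mathrm M_k)$ holds with $\lambda_j=\mu_j=(-1)^{j-1}a$ for all $j\le k$, then $ak\le p$ or $ak=p+1=q+1$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), take $k=1$, $r=|a|/(p+1)$ and $s=|b|/(q+1)$.

For (b), let $\sum\zeta_i=a$ and $\sum\zeta_i^2=\lambda_2$. Then $\sum|\zeta_i|^2\ge\lambda_2$, and also $\sum|\zeta_i|^2=2\sum(\operatorname{Re}\zeta_i)^2-\lambda_2\ge2a^2/(p+1)-\lambda_2$. We may thus take $r^2=N/(p+1)$ and $s^2=N'/(q+1)$.

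For (c), we use positivity of the Fej\'er kernel, as is customary for power sums. With $w_j=1-j/(k+1)$, it gives $1+2\operatorname{Re}\sum_{j=1}^kw_j\zeta^j\ge0$ whenever $|\zeta|\le1$. Suppose that $n$ numbers $\zeta_i$, of maximum modulus $\rho$, have the prescribed power sums. Adding the inequalities for $\zeta=-\zeta_i/\rho$, we obtain
\[
n\ge\Phi(\rho),\qquad\text{where }\ \Phi(\rho)=2a\textstyle\sum_{j=1}^kw_j\rho^{-j}.
\]
The function $\Phi$ is strictly decreasing and $\Phi(1)=ak$. We may take $r=\Phi^{-1}(p+1)$ and $s=\Phi^{-1}(q+1)$. If $ak\ge p+1$ and $ak>q+1$, this gives $rs>1$.
\end{proof}

\section{Grids}\label{gr}
For $i,j\ge1$, an \emph{$(i,j)$-grid} is a mapping $\PP^i\times\PP^j\to Z$ which pulls $x$ and $y$ back to the hyperplane classes of $\PP^i$ and $\PP^j$, respectively. It sends each $\PP^i\times\{\mathrm{pt}\}$ isomorphically onto a linear subspace of a fibre of $\pi'$, and each $\{\mathrm{pt}\}\times\PP^j$ onto a linear subspace of a fibre of $\pi$.

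A $W$-line $\ell$ and a $V$-line $\ell'$ through $z$ are said to \emph{commute at} $z$ if some grid $\ell\times\ell'\to Z$ restricts to the inclusions on $\ell\times\{z\}$ and $\{z\}\times\ell'$. This notion is symmetric in $\pi$ and $\pi'$. The $W$-lines and $V$-lines through $z$ are parametrized by $\PP(W_z)$ and $\PP(V_z)$.

\begin{lemma}\label{spl}
For any $W$-line $\ell$, all summands of $V|_\ell$ have degrees $\le0$, and $\cE|_\ell\cong\cO\oplus V|_\ell$. A $V$-line commutes with $\ell$ at $z$ if and only if it is tangent at $z$ to the maximal trivial subbundle of $V|_\ell$. If the rank $\nu(\ell)$ of that subbundle is positive, there is a $(1,\nu(\ell))$-grid.
\end{lemma}

\begin{proof}
On $\ell\times_XZ=\PP(\cE|_\ell)$, the pullback of $y$ from the second factor equals $c_1(\cO(1))$. Indeed, both classes have degree $1$ on the fibres and $0$ on the diagonal section. As $y$ is nef, all summands of $\cE|_\ell$ have degrees $\le0$. The subbundle $\cO$ therefore splits off.

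The sections of $\PP(\cE|_\ell)$ on which $y$ has degree $0$ correspond to trivial line subbundles. They sweep out the projectivized maximal trivial subbundle $\ell\times\PP^{\nu(\ell)}$, whose mapping to $Z$ is a grid if $\nu(\ell)>0$. Conversely, a grid $\ell\times\ell'\to Z$ extending the inclusion of $\ell$ factors through $\ell\times_XZ$, and its image there is swept out by such sections.
\end{proof}

In particular, $a,b\ge0$ and $\nu(\ell)\ge p-a$. Equality holds in the last inequality exactly when all summands of $V|_\ell$ have degree $0$ or $-1$.

\begin{lemma}\label{oneg}
If there is a $(1,j)$-grid, then $a=b$, and $\sum_ix_i^m=(-1)^{m-1}ay^m$ on its factor $\PP^j$ for $1\le m\le j$. If moreover $a>0$, then $j<q$.
\end{lemma}

\begin{proof}
Pull (\ref{tan}) back to $\PP^1\times\PP^j$. Classes in $A^X$ and $A^Y$ come from the first and second factor, respectively, and $x^2=0$. The expression in (\ref{tan}) becomes $(p+1-ax)e^y-(1+x)\sum e^{-x_i}$. Its coefficient of $x$, namely $-ae^y-\sum e^{-x_i}$, must be constant. This proves the formula, and the case $m=1$ gives $a=b$.

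On $\PP^j$ we now have $c(W)=(1+y)^{-a}$, so that $c_j(W)\ne0$ if $a>0$. The factor $\PP^1$ provides a nowhere zero section of $W|_{\PP^j}$. Hence $j<q$.
\end{proof}

Set $\xi=c_1(\cO_{\PP(W)}(1))$ and $\eta=c_1(\cO_{\PP(V)}(1))$.

\begin{lemma}\label{dif}
Let a projective manifold $S$ be mapped to $\PP(W)\times_Z\PP(V)$ so that a dense subset of $S$ goes to commuting pairs of lines. If $\sum_{i,j\ge1}c_{ij}x^iy^j\in A^X+A^Y$, with $c_{ij}\in\C$, then
\[
\textstyle\sum c_{ij}\,h_{i-1}(x,x+\xi)\,h_{j-1}(y,y+\eta)=0\quad\text{in }H^*(S).
\]
\end{lemma}

\begin{proof}
Let $C,C'\to S$ be the induced families of $W$-lines and $V$-lines. Map $G=C\times_SC'$ to $X\times Y$, using $\pi$ on $C$ and $\pi'$ on $C'$. Over a commuting pair, this mapping factors through $Z$. So the image of $G$ lies in that of $Z$, and a resolution of some component of $G\times_{X\times Y}Z$ maps onto $G$. By Remark~\ref{std}(a), every class on $X\times Y$ that vanishes on $Z$ also vanishes on $G$.

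Let $\tilde x,\tilde y$ be the pullbacks of $x,y$ under $C\to X$ and $C'\to Y$. We conclude that $\sum c_{ij}\tilde x^i\tilde y^j$ is the sum of a class from $C$ and a class from $C'$. Its integral over the fibres of $G\to S$ is therefore zero.

Now $C$ is the projectivization of the preimage of $\cO_{\PP(W)}(-1)$ in $\cE'$, and $\tilde x-x=c_1(\cO_C(1))$. Thus $(\tilde x-x)(\tilde x-x-\xi)=0$, and the fibre integral of $\tilde x^i$ is $h_{i-1}(x,x+\xi)$. The same applies to $C'$.
\end{proof}

We will use Lemma~\ref{dif} to verify the condition
\begin{equation}\tag{$\mathrm I_m$}
\begin{gathered}
\text{the classes $x^iy^j$ with $i,j\ge1$ and $i+j\le m$}\\
\text{are linearly independent modulo }A^X+A^Y.
\end{gathered}
\end{equation}

\begin{lemma}\label{ind}
Assume $(\mathrm I_m)$, where $2\le m\le\min(p,q)$. Then $(\mathrm M_m)$ holds, and $\lambda_j=\mu_j=(-1)^{j-1}a$ for all $j<m$.
\end{lemma}

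\begin{proof}
Let $n\le m$, and assume $(\mathrm M_{n-1})$. By (\ref{lh}), any $\gamma\in A^Y_n$ has the form $\gamma'+\sum_{j=1}^nc_jx^{n-j}y^j$ with $\gamma'\in A^X_n$. Condition $(\mathrm I_m)$ gives $c_j=0$ for $j<n$. Hence $\gamma-c_ny^n\in A^X\cap A^Y$, and $\gamma=c_ny^n$ by Lemma~\ref{cap}. By symmetry, $(\mathrm M_n)$ follows.

For $j<m$, the coefficient of $x^jy$ in (\ref{tan}) is $((-1)^j\lambda_j+b)/j!$, and it must vanish. For $j=1$ this gives $a=b$. The formula for $\lambda_j$ follows, and that for $\mu_j$ is symmetric.
\end{proof}

\begin{remark}\label{two}
Suppose that a grid exists and $a>0$. By Lemma~\ref{oneg}, $a=b$ and $p,q\ge2$. Restriction to a $(1,1)$-grid proves $(\mathrm I_2)$, and hence $(\mathrm M_2)$. We abbreviate $\lambda=\lambda_2$ and $\mu=\mu_2$. On a plane in a fibre of $\pi'$, we have $\lambda=c_1(\cE)^2-2c_2(\cE)$. So $\lambda$, and likewise $\mu$, is an integer congruent to $a$ modulo $2$.

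The part of (\ref{tan}) of degree three says that $(a+\lambda)x^2y-(a+\mu)xy^2\in A^X+A^Y$. Thus, on every $S$ as in Lemma~\ref{dif},
\begin{equation}\label{uv}
(a+\lambda)(2x+\xi)=(a+\mu)(2y+\eta).
\end{equation}
\end{remark}

\begin{remark}\label{lns}
The $W$-lines form a Grassmann bundle $\cG\to Y$, whose universal family is the $\PP^1$-bundle $\rho:\PP(W)\to\cG$. The vertical bundle of $\rho$ is $\cO_{\PP(W)}(-1)$. By the last paragraph of the proof of Lemma~\ref{dif}, $\rho_*x^i=h_{i-1}(x,x+\xi)$. In particular, $u=2x+\xi$ and $x(x+\xi)$ come from $\cG$. The class $u$ restricts to the Pl\"ucker class on the fibres of $\cG\to Y$.
\end{remark}

\section{Proof of Theorem~\ref{dbl}, first part}\label{p1}
This section and the next are devoted to the following statement.

\begin{proposition}\label{main}
Let a primitive double bundle with $q\le p$ contain a grid. Then one of the following holds.
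\begin{enumerate}
\item[(i)] All summands of $V$ on $W$-lines, and of $W$ on $V$-lines, have degree $0$ or $-1$.
\item[(ii)] $q=2$, and $Z$ is $B_3(1,3)$ or $Z^\dagger$.
\end{enumerate}
\end{proposition}

Assume that (i) fails. Then $a=b\ge2$, and Remark~\ref{two} applies.

\begin{lemma}\label{fej}
If $(\mathrm I_{m+1})$ holds, with $2\le m<q$, then $p\ge a+m$. The inequality is strict if $q<p$.
\end{lemma}

\begin{proof}
Otherwise, Lemma~\ref{ind} and Corollary~\ref{ineq}(c) give $am\le a+m$. Hence $a=m=2$ and $\lambda=\mu=-2$. The values of $h_1,h_2$ are then $2x,x^2$ on the roots $y_i$, and $2y,y^2$ on the roots $x_i$. Thus $d\ge2$ by (\ref{seg}), and
\[
\delta_0:\delta_1:\delta_2=1:2:1=\delta_{d-2}:\delta_{d-1}:\delta_d.
\]
The ratios $\delta_j/\delta_{j-1}$ are nonincreasing, while $\delta_2/\delta_1<\delta_{d-1}/\delta_{d-2}$. So $d=2$, and (\ref{seg}) yields $\prod_{i=0}^q(1-x_i)=(1+y)^{-2}$. In degree $q+2\le\dim Y$, the left side vanishes and the right side does not.
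\end{proof}

In the rest of this section we assume that $a<p$, and put $k=p-a$. By Lemmas~\ref{spl} and~\ref{oneg}, $k\le\nu(\ell)<q$ for every $W$-line $\ell$.

\begin{lemma}\label{kone}
We have $q<p$ and $k=1$, and $V|_\ell\cong\cO\oplus\cO(-1)^{p-1}$ for every $W$-line $\ell$.
\end{lemma}

\begin{proof}
Fix $z\in Z$, and let $\nu_0$ be the minimum of $\nu$ on $\PP(W_z)$. Over the open set where $\nu=\nu_0$, the pairs commuting at $z$ form a bundle of linear spaces $\PP^{\nu_0-1}$. Let $S$ be a resolution of its closure in $\PP(W_z)\times\PP(V_z)$. On $S$ we have $x=y=0$, $\xi^q=0$ and $\xi^{q-1}\eta^{\nu_0-1}=1$.

Suppose that $n\le k$ and $\sum_{j=0}^nc_jx^{n-j+1}y^{j+1}\in A^X+A^Y$, with some $c_j\ne0$. Lemma~\ref{dif} gives $\sum c_j\xi^{n-j}\eta^j=0$ on $S$. Let $j$ be the largest index with $c_j\ne0$. If $j<k$, multiplication by $\xi^{q-1-n+j}\eta^{\nu_0-1-j}$ shows that $c_j=0$. So $j=n=k$. This proves $(\mathrm I_{k+1})$.

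If some $W$-line had $\nu>k$, restriction to a $(1,k+1)$-grid would give $c_k=0$ as well, proving $(\mathrm I_{k+2})$. Lemma~\ref{fej}, with $m=k+1$, would then give $p\ge a+k+1$, which is false. Thus $\nu=k$ for all $W$-lines, and the summands of $V$ on them have degree $0$ or $-1$.

If $p=q$, the same argument applies to $W$, and (i) holds. Hence $q<p$. Finally, if $k\ge2$, Lemma~\ref{fej} with $m=k$ gives the false inequality $p>a+k$.
\end{proof}

\begin{lemma}\label{emb}
There are a line bundle $L$ on $Z$ with $c_1(L)=2y-2x$ and an embedding $W\otimes L\subset V$ as a subbundle. At every point, the embedding sends the direction of a $W$-line to that of the $V$-line commuting with it.
\end{lemma}

\begin{proof}
The trivial summands of the bundles $V|_\ell$ form a line subbundle $K$ of the pullback of $V$ to $\PP(W)$. Let $K$ restrict to $\cO(-n)$ on the fibres $\PP(W_z)$. If $n=0$, one $V$-line commutes with all $W$-lines through $z$. Then $W$ is trivial on it, contrary to $b>0$. So $n\ne0$.

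Take a plane $\Pi$ in a fibre of $\pi'$, and consider the flag manifold $\PP(T\Pi)\subset\PP(W)$. Here $x$ and $u$ are the hyperplane classes of $\Pi$ and of the dual plane. Both $K$ and $(V/K)\otimes\cO_\Pi(1)$ are trivial on the fibres of $\rho$, so they come from the dual plane. In particular, $c_1(K)=-nu$. The bundle $V\otimes\cO_\Pi(1)$ comes from $\Pi$. Since bundles on planes have $\ch_3=0$, so does $K\otimes\cO_\Pi(1)$. This reads $0=(x-nu)^3=3n(n-1)$, and hence $n=1$.

Consequently, $K=\cO_{\PP(W)}(-1)\otimes L$ for a line bundle $L$ on $Z$, and the inclusion of $K$ gives the embedding. On a $W$-line $\ell$, the bundle $T\ell\otimes L=K$ is trivial, so $L$ has degree $-2$. On the $V$-line $\ell'$ of a $(1,1)$-grid, the grid provides a trivial line subbundle of $W$ whose product with $L$ is sent onto $T\ell'$. So $L$ has degree $2$ on $\ell'$.
\end{proof}

Let $\cR=V/(W\otimes L)$. On a fibre $\PP^p$ of $\pi$, the bundle $\cR$ has rank $p-q>0$ and degree $p+1+a-2q=2(p-q)$. The Chern polynomials of $\cR$ and $W\otimes L$ on this fibre have degrees adding up to at most $p$. Their product, as a polynomial in a variable $t$, is therefore
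\[
(1+t)^{p+1}-t^{p+1}=\prod_{\zeta^{p+1}=1,\ \zeta\ne1}\big(1+(1-\zeta)t\big).
\]
So $2(p-q)$ is a sum of $p-q$ distinct numbers $1-\zeta$ with $|\zeta|=1$. This forces $p-q=1$, and $\cR$ restricts to $\cO(2)$.

A nowhere zero section of $\Omega^1_{\PP(U)}(2)$ is the same as a nondegenerate skew form on $U$. The surjection $V\to\cR$ thus gives $\cE\cong\cE^*\otimes\cR$. On a $W$-line, $\cE\cong\cO^2\oplus\cO(-1)^{p-1}$, which is isomorphic to a twist of its dual only if $p=3$. Hence
\[
p=3,\qquad q=a=b=2,\qquad c_1(\cR)=2y-x.
\]

On a fibre $\PP^3$ we have $\ch W=e^{-2y}(4e^y-1-e^{2y})$, so $\mu=0$. Formula (\ref{uv}) for $S=\PP(W_z)$, where $\xi=\eta$, gives $\lambda=0$. The isomorphism $\cE\cong\cE^*\otimes\cR$ means that $f_X(T)=f_X(x-T)$, which determines the coefficient of $T$ in $f_X$. We obtain
\[
f_X=T^4-2xT^3+2x^2T^2-x^3T+c,\qquad f_Y=T^3-2yT^2+2y^2T-c',
\]
with $c\in A^X$ and $c'\in A^Y$. Now $0=f_X(y)+yf_Y(x)=c+y^4-yc'$, so $c=0$ by Lemma~\ref{cap}. Finally, $x=c_1(\det W\otimes L)$. Lemma~\ref{rec} shows that $Z=B_3(1,3)$.

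\section{Proof of Theorem~\ref{dbl}, second part}\label{p2}
We continue the proof of Proposition~\ref{main}, now assuming that $a=b\ge p\ge q\ge2$. By Corollary~\ref{ineq}(a), there are two cases:
\[
\text{(A)}\quad a=q+1\ \text{ and }\ p\in\{q,q+1\},\qquad\qquad\text{(B)}\quad a=p=q.
\]

We evaluate the number $N$ of Corollary~\ref{ineq}(b), using the parity of $\lambda$. If $a=p+1$, then $N=a+|\lambda-a|$. If $a=p$, then $N=\lambda$ for $\lambda\ge p$, and $N=2p-2-\lambda+2/(p+1)$ for $\lambda\le p-2$. The same formulas, with $q,\mu$, hold for $N'$. In particular, $N,N'\ge a$.

In case (A), $\mu\ne a$ would give $NN'\ge a(a+2)>(p+1)(q+1)$. In case (B), $\lambda\le p-4$ would give $NN'\ge p\,(p+2+2/(p+1))>(p+1)^2$. Therefore
\begin{equation}\label{lm}
\begin{aligned}
&\text{in case (A):}&&\mu=a,\ \text{ and also $\lambda=a$ if $p=q$};\\
&\text{in case (B):}&&\lambda,\mu\ge p-2.
\end{aligned}
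\end{equation}
In both cases $a+\mu>0$, and Lemma~\ref{oneg} excludes $(1,2)$-grids. So $\nu\le1$, that is, a $W$-line commutes at a given point with at most one $V$-line. If $p=q$, the symmetric statement holds too.

Let $\Theta$ be the set of points $z$ such that all $W$-lines through $z$ have $\nu=1$. By semicontinuity, it is a closed algebraic subset of $Z$.

\begin{lemma}\label{tht}
If $p=q$, then $x$ and $y$ have the same positive degree on every curve in $\Theta$. In particular, $\Theta$ contains no $W$-line.
\end{lemma}

\begin{proof}
Let $C$ be the normalization of such a curve. Assigning to each $W$-line the $V$-line commuting with it, we obtain a mapping $\PP(W|_C)\to\PP(V|_C)$ over $C$. It is injective on the fibres $\PP^{p-1}$, and hence an isomorphism. So $V|_C\cong W|_C\otimes L$ for a line bundle $L$ on $C$, and $\eta=\xi-c_1(L)$ on $S=\PP(W|_C)$.

Formula (\ref{uv}) gives first $\lambda=\mu$ and then, as $a+\mu\ne0$, the equality $c_1(L)=2(y-x)$. By (\ref{c1}), we have on $C$
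\[
(p+1+a)(y-x)=c_1(V)-c_1(W)=2p(y-x).
\]
Since $a\ge p$, it follows that $x=y$ on $C$. The degree is positive because $x+y$ is ample.
\end{proof}

\begin{lemma}
Case {\rm(A)} does not occur.
\end{lemma}

\begin{proof}
Suppose first that $W$ has a trivial summand on every $V$-line. Then, for each $z$, the subvariety $\{\nu=1\}$ of $\PP(W_z)$ maps onto $\PP(V_z)$. This forces $p=q$ and $\Theta=Z$, contradicting Lemma~\ref{tht}. Hence, on a general $V$-line,
\begin{equation}\label{gen}
\cE'\cong\cO\oplus W\cong\cO\oplus\cO(-1)^{q-1}\oplus\cO(-2).
\end{equation}
By (\ref{lm}), $\sum(y-x_i)=0$ and $\sum(y-x_i)^2=0$. Equivalently, $c_1(\cE')=(q+1)(x-y)$ and $2(q+1)\ch_2\cE'=c_1(\cE')^2$. We show that $\cE'$ is semistable for some ample class. In view of Remark~\ref{std}(c), this contradicts (\ref{gen}).

Let $\cF\subset\cE'$ be a saturated subsheaf of rank $t$, with $0<t\le q$. It is a subbundle outside a set of codimension at least two, which general lines of both kinds avoid. Write
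\[
c_1(\cF)=t(x-y)+\sigma x+\sigma'y,\qquad\sigma,\sigma'\in\mathbb Z.
\]
By (\ref{gen}), $\sigma'\le1$, and equality implies that $\cF$ contains the Euler subbundle $\cO$. On a general $W$-line $\ell$, lying in a fibre $\PP(U)$, we have $\cE'=U\otimes\cO(1)$. So $\sigma\le0$, and equality implies that $\cF|_\ell=U_0\otimes\cO(1)$ for a subspace $U_0\subset U$.

The two equalities cannot both hold. If they did, then $\ell\subset\PP(U_0)$, and so the image of $\cF_z$ in $W_z$ would contain $T_z\ell$, for general $z$ and general $\ell$ through $z$. This would give $t=q+1$. Hence $\sigma\le0$ and $\sigma+\sigma'\le0$.

Let $n=\dim Z$ and $H=y+\epsilon x$, with a small rational $\epsilon>0$. The numbers $xH^{n-1}$ and $yH^{n-1}$ are positive, of exact orders $\epsilon^{q-1}$ and $\epsilon^q$. So we may fix $\epsilon$ such that $xH^{n-1}\ge yH^{n-1}$. Then $(\sigma x+\sigma'y)H^{n-1}\le0$ for every $\cF$, which is semistability.
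\end{proof}

We are left with case (B). As $\Theta\ne Z$, a general $W$-line has $\nu=0$. Since $\chi(V|_\ell)=0$, the lines with $\nu=1$ form the zero set of the canonical section of $(\det R\rho_*V)^{-1}$ on $\cG$, and this section is not identically zero. (This is the usual divisor of jumping lines.) Remark~\ref{lns} gives
\[
\rho_*x=1,\quad\rho_*\xi=-2,\quad\rho_*x^2=u,\quad\rho_*(x\xi)=-u,\quad\rho_*\xi^2=0.
\]
As $2\ch_2V=(p+1)y^2-2pxy+\lambda x^2$, the Grothendieck--Riemann--Roch theorem yields
\[
-c_1(R\rho_*V)=-\rho_*\big(\ch_2V-\tfrac12c_1(V)\xi\big)=\tfrac12(p-\lambda)\,u-y.
\]
This class is effective. Restriction to a general fibre of $\cG\to Y$ shows that $\lambda\le p$. Also $\lambda\ne p$, since $-y$ is not effective. By (\ref{lm}), $\lambda=p-2$. By symmetry, $\mu=p-2$.

Over each fibre $\PP(U)$ of $\pi'$, our section is thus linear in the Pl\"ucker coordinates. In other words, it is a skew form on $U$, and the lines with $\nu=1$ are the isotropic ones. Globally we obtain a skew form
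\[
\textstyle\bigwedge^2\cE'\to\mathcal N,\qquad c_1(\mathcal N)=u-y-\xi=2x-y,
\]
where $\mathcal N$ is a line bundle on $Z$. The set $\Theta\cap\PP(U)$ is the projectivized kernel of the form on $U$. By Lemma~\ref{tht}, the kernel has dimension at most one everywhere.

If $q$ were odd, the form would be nondegenerate. Then $2c_1(\cE')=(q+1)c_1(\mathcal N)$, that is, $2q=q+1$, which is false. So $q$ is even, and the kernel is a line subbundle of $\cE'$ with first Chern class
\[
c_1(\cE')-\tfrac q2\,c_1(\mathcal N)=x-\tfrac q2\,y.
\]
Along $\Theta$, the kernel coincides with $\cO$. Now $\Theta$ maps onto $Y$, so it contains a curve, and Lemma~\ref{tht} gives $q=2$.

Thus $p=q=a=2$ and $\lambda=\mu=0$, so that
\[
f_X=T^3-2xT^2+2x^2T-c,\qquad f_Y=T^3-2yT^2+2y^2T-c'.
\]
From $0=f_X(y)+f_Y(x)=(x^3-c)+(y^3-c')$ and Lemma~\ref{cap}, we get $c=x^3$. Finally, $x=2c_1(\mathcal N)-c_1(W)$. Lemma~\ref{rec} shows that $Z=Z^\dagger$, which completes the proof of Proposition~\ref{main}.

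\section{Proof of Theorem~\ref{dbl}, third part}\label{p3}
If $Z$ has no grids, we build from it another double bundle which does have them.

\begin{proposition}\label{nog}
If a primitive double bundle contains no grid, then $V$ has the same splitting type on all $W$-lines.
\end{proposition}

\begin{proof}
By Lemma~\ref{spl}, all summands of $V$ on $W$-lines and of $W$ on $V$-lines have negative degrees. Hence $a\ge p$ and $b\ge q$. The assertion is clear if $p=1$ or $a\le p+1$, so let $p\ge2$ and $a\ge p+2$. Corollary~\ref{ineq}(a) then gives $b=q$. By Remark~\ref{std}(g), $W\cong\cO(-1)^q$ on every fibre of $\pi$.

Locally over $X$, the bundle $W$ is therefore the product of $\cO(-1)$ and a bundle pulled back from $X$. So $Z'=\PP(W)$ equals $Z\times_XX'$ for a $\PP^{q-1}$-bundle $X'\to X$. The projection $Z'\to X'$ is a $\PP^p$-bundle. Its vertical bundle is the pullback of $V$, and $\cO_{\PP(W)}(-1)$ has degree $-1$ on its fibres.

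Let $\widetilde Z=Z'\times_{\cG}Z'$ be the manifold of triples $(\ell,z_1,z_2)$, where $\ell$ is a $W$-line and $z_1,z_2\in\ell$. The diagonal $\Delta\cong Z'$ is a divisor with normal bundle $\cO_{\PP(W)}(-1)$. By Remark~\ref{std}(e), we may blow it down along $Z'\to X'$, obtaining a compact complex manifold $\widehat Z$. The two mappings $\widetilde Z\to Z'\to X'$ descend to
\[
\hat\pi_1,\hat\pi_2:\widehat Z\to X'.
\]
They are submersions, since they are so off the image of $\Delta$, and this image is a section of both.

Each fibre of either mapping $\widetilde Z\to X'$ is a $\PP^1$-bundle over $\PP^p$, on which $\Delta$ cuts out a section with normal bundle $\cO(-1)$. It is thus the blow-up of $\PP^{p+1}$ at a point. So $\hat\pi_1,\hat\pi_2$ are $\PP^{p+1}$-bundles, and $\widehat Z$ is projective.

Fix a $W$-line $\ell$ and a point $z_2\in\ell$. As $z_1$ varies, the triples $(\ell,z_1,z_2)$ trace out a line $\hat\ell$ in a fibre of $\hat\pi_2$, which $\hat\pi_1$ does not contract. Hence $\widehat Z$ is a double bundle.

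Let $\widehat V=\operatorname{Ker}d\hat\pi_1$. In the fibres of $\hat\pi_1$, the blow-down has the local form $(t,w)\mapsto(t,tw)$, where $\Delta=\{t=0\}$ and $w$ is a coordinate on $\PP^p$. Its differential gives an exact sequence on $\widetilde Z$,
\[
0\to T_2\to\widehat V\to V_1\otimes\cO(\Delta)\to0,
\]
in which $T_2$ and $V_1$ have the fibres $T_{z_2}\ell$ and $V_{z_1}$. On $\hat\ell$, the bundle $T_2$ is trivial and $\cO(\Delta)$ has degree one. The summands of $V|_\ell\otimes\cO(1)$ have degrees $\le0$, so the sequence splits there:
\begin{equation}\label{hat}
\widehat V|_{\hat\ell}\cong\cO\oplus\big(V|_\ell\otimes\cO(1)\big).
\end{equation}

By Lemma~\ref{cls}, the equivalence class of $\widehat Z$ containing $\hat\ell$ is a primitive double bundle. It contains a grid, by (\ref{hat}) and Lemma~\ref{spl}. Both of its fibre dimensions equal $p+1\ge3$, so it satisfies (i) of Proposition~\ref{main}. By (\ref{hat}), all summands of $V|_\ell$ have degree $-1$ or $-2$. Their multiplicities are determined by $p$ and $a$.
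\end{proof}

We can now prove Theorem~\ref{dbl}. Let $Z$ be primitive, and different from $B_3(1,3)$ and $Z^\dagger$. It is projective of Picard number two, by Sections~\ref{cf} and~\ref{cr}. By Propositions~\ref{main} and~\ref{nog}, the splitting types of $V$ on $W$-lines and of $W$ on $V$-lines are constant. As $\ell\times_XZ=\PP(\cO\oplus V|_\ell)$ for a $W$-line $\ell$, and symmetrically, Theorem~\ref{ors} shows that $Z$ is rational homogeneous. The projections $\pi,\pi'$ are its two extremal contractions, so $Z$ is a model.

For an arbitrary double bundle, the fibres of the submersion $Z\to B$ of Lemma~\ref{cls} are thus models, all with the same $(p,q,a,b)$ and the same dimension. According to the table, these data determine the manifold. (The quadruple fails only to distinguish $Z^\dagger$ from $A_4(2,3)$, whose dimensions are $7$ and $8$.) By Remark~\ref{std}(f), $Z\to B$ is locally trivial. In a local trivialization over a connected set, the homology classes of $V$-lines and $W$-lines are constant. Hence so are the two contractions of the fibre. This proves Theorem~\ref{dbl}.

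\section{Proof of Theorem~\ref{kil}}\label{p4}
Assume (i). We use \cite[Lemmas 7.4, 10.1 and 10.2]{D}, which hold in all dimensions. They state that the critical set of $\tau$ consists of two connected complex submanifolds, namely, the minimum level $X$ and the maximum level $Y$. They also state that $\nabla v$ acts on the normal bundles of $X$ and $Y$ as multiplication by $c$ and $-c$, for one constant $c>0$, and that the flow of $Jv$ is periodic. The commuting holomorphic fields $v/c$ and $Jv/c$ thus generate an action as in (ii).

Assume (ii), and let $X,Y$ be the fixed components with weights $1$ and $-1$. The Bia\l ynicki-Birula decomposition holds for compact K\"ahler manifolds \cite{CS}. It makes $M\smallsetminus Y\to X$ an equivariantly locally trivial bundle whose fibre is the normal space. Since all weights equal $1$, the transition functions are linear. So $M\smallsetminus Y$ is a vector bundle $N_X$ over $X$, with $\C^*$ acting by scalars. Likewise, $M\smallsetminus X$ is a vector bundle $N_Y$ over $Y$, with the inverse action. Hence
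\[
Z=\big(M\smallsetminus(X\cup Y)\big)/\C^*=\PP(N_X)=\PP(N_Y).
\]
If $N_Y$ has rank one, then $M=\PP(\cO\oplus N_X)$ and (iii) holds. The case where $N_X$ has rank one is symmetric.

Otherwise, let $\cL$ be the tautological line bundle of $\PP(N_X)$. That of $\PP(N_Y)$ is then $\cL^{-1}$. So $\cL$ has degree $-1$ on $V$-lines and $1$ on $W$-lines, and $Z$ is a double bundle. The manifold $M$, with its action, is recovered from $Z$ and $\cL$ by gluing
\[
N_X=(\pi_*\cL^{-1})^*\quad\text{and}\quad N_Y=(\pi'_*\cL)^*
\]
along the complement of the zero section in $\cL$.

By Theorem~\ref{dbl}, $Z$ is a bundle over a compact K\"ahler manifold $B$, with a model $F$ as its fibre. Over a small ball $B_0\subset B$, it equals $B_0\times F$. Since $F$ is Fano, line bundles on $B_0\times F$ are determined by their Chern classes. Thus $\cL$ is there the pullback of the line bundle on $F$ with class $x-y$. The gluing construction applied to $F$ and this line bundle produces $D(F)$. The part of $M$ over $B_0$ is therefore equivariantly isomorphic to $B_0\times D(F)$, which proves (iii).

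Assume (iii), with base $B$ and fibre $D\subset\PP(E\oplus E')$. We may take the embedding to be given by the complete linear system of $\cO(1)$. Indeed, $D$ is a union of lines joining $\PP(E)$ to $\PP(E')$, so $\C^*$ has just two weights on $H^0(D,\cO(1))$. Automorphisms of $D$ commuting with $\C^*$ then extend to elements of $(\mathrm{GL}(E)\times\mathrm{GL}(E'))/\C^*$. So $M$ is an invariant submanifold of a bundle $P\to B$ with fibre $\PP(E\oplus E')$ and this structure group.

Choose a smooth reduction of the structure group to a maximal compact subgroup. Locally over $B$, this presents $P$ as the projectivization of an orthogonal sum of two Hermitian holomorphic bundles, whose metrics are defined up to a common factor. The function
\[
\tau([e+e'])=|e'|^2/(|e|^2+|e'|^2)
\]
and the induced metric on the relative anticanonical bundle of $P$ are globally defined. Add to the curvature form of this metric a large multiple of a K\"ahler form of $B$. The result is a K\"ahler form on $P$, restricting to a fixed multiple of the Fubini--Study form on each fibre.

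The orthogonal complement of the fibres is the horizontal distribution of the Chern connection, along which $\tau$ is constant. So $\nabla\tau$ is the fibrewise gradient. As in \cite[Example 4.5]{D}, it is a constant multiple of the generator of $(0,\infty)$, and $Q$ is a constant multiple of $\tau(1-\tau)$. Since $\nabla\tau$ is tangent to $M$, the same holds for the induced metric on $M$. Multiplying $\tau$ by a constant, we obtain (i).

Finally, if $\dim B>0$, a K\"ahler class of $B$ pulls back to a nonzero class on $M$ that vanishes on the fibres. Then $b_2(M)\ge2$. This completes the proof of Theorem~\ref{kil}.

\end{document}
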